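\documentclass[a4paper,10pt]{scrartcl}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\B}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\newcommand{\wt}{\mathsf w}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Complex deformations of Schottky groups and optimality of the fractal Weyl exponent}
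\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Schottky manifold whose limit set has dimension $\delta$ has $O(T^{1+\delta})$ resonances up to height $T$ in any vertical strip. We show that this exponent cannot be lowered, for any value of $\delta$. Starting from an arbitrary Schottky group, we add one generator in a hyperbolic space of higher dimension. This gives Schottky manifolds with almost the same $\delta$ which have at least $T^{1+\delta-\varepsilon}$ resonances in a fixed strip, for arbitrarily large $T$. The proof uses a complex deformation along which a twisted Selberg zeta function nearly factorizes into the zeta functions of $T^{\delta-\varepsilon}$ single geodesics. Subharmonicity then carries the zeros back to real groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a convex co-compact hyperbolic manifold $X=\Gamma\backslash\Hy^{n+1}$ and its positive Laplacian $\Delta_X$. The resolvent $(\Delta_X-s(n-s))^{-1}$, defined at first for $\re s>n$, has a meromorphic continuation to $\C$ \cite{MM87}. Its poles are the resonances of $X$. We count them with multiplicity and put
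\[
 \cN_X(A,T):=\#\{s\in\operatorname{Res}(X):\ \re s>-A,\ 1\le\im s\le T\}.
\]
The fractal Weyl law, which goes back to Sj\"ostrand \cite{Sjo90}, relates the growth of this function to the Hausdorff dimension $\delta=\delta(X)$ of the limit set of $\Gamma$.

Much is known about upper bounds. For every fixed $A$ one has
\begin{equation}\label{eq:upper}
 \cN_X(A,T)=O(T^{1+\delta}).
\end{equation}
This was proved by Zworski \cite{Zwo99} for surfaces, by Guillop\'e, Lin and Zworski \cite{GLZ04} for Schottky groups in all dimensions, and by Datchev and Dyatlov \cite{DD13} in general. To the right of the line $\re s=\delta/2$ the exponent has been improved several times \cite{Nau14,Dya19,Cun26,Soa26}.

In wide strips the exponent $1+\delta$ is conjectured to be sharp \cite[(1.1)]{GLZ04}, \cite{LSZ03}. Numerical experiments support this \cite{GLZ04,Bor14,Dya19}, and testing such conjectures was the motivation for the symmetry factorization of Borthwick and Weich \cite{BW16}. The rigorous lower bounds are far weaker. Those of Guillop\'e and Zworski \cite{GZ99} and of Perry \cite{Per03} are sublinear in $T$; see also \cite{GN09,JN12}. The bound \eqref{eq:upper} is attained when $\Gamma$ is a co-compact lattice of a totally geodesic subspace, but then the limit set is a round sphere. It is also attained in exactly solvable quantum maps \cite{NZ07}. We know of no lower bound of the form $T^{1+c}$, $c>0$, in the literature for any Schottky group.

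Like most of the works above, we study resonances through the Selberg zeta function $Z_X$, whose definition is recalled in Section~\ref{sec:zeta}.

\begin{thm}[Patterson--Perry \cite{PP01}, see also \cite{BP02}]\label{thm:PP}
For an orientable convex co-compact hyperbolic manifold $X$, the non-real zeros of $Z_X$ and the non-real resonances coincide, with multiplicities.
\end{thm}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Gamma_0$ be a Schottky group whose limit set has dimension $\delta_0$, and let $\varepsilon>0$. There is a real analytic three-parameter family of Schottky manifolds $X$, with fundamental group $\Gamma_0*\Z$ and $\delta_0\le\delta(X)\le\delta_0+\varepsilon$, which has the following properties.
\begin{enumerate}
\item[(i)] For every $A>1$ there is a set of parameters of positive measure on which
\begin{equation}\label{eq:lower}
 \cN_X(A,T)\ge T^{1+\delta(X)-\varepsilon}
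\end{equation}
holds for arbitrarily large $T$.
\item[(ii)] For almost every parameter there is an $A$ such that \eqref{eq:lower} holds for arbitrarily large $T$.
\item[(iii)] For almost every parameter, \eqref{eq:lower} holds with $A=(\log\log T)^2$ for all sufficiently large $T$.
\end{enumerate}
\end{thm}

For example, $\Gamma_0$ may be the group of any non-elementary convex co-compact surface \cite{But98}. Since every positive number occurs as some $\delta_0$, the exponent in the theorem of Guillop\'e, Lin and Zworski is optimal everywhere.

\begin{cor}\label{cor:main}
For all $\delta_*>0$ and $\varepsilon>0$ there is a Schottky manifold $X$ with $|\delta(X)-\delta_*|\le\varepsilon$ and
\[
 1+\delta(X)-\varepsilon\le\limsup_{T\to\infty}\frac{\log\cN_X(1+\varepsilon,T)}{\log T}\le1+\delta(X).
\]
\end{cor}

These results do not settle the conjecture for an individual manifold. The dimension of $X$ grows like $1/\varepsilon$, its limit set lies in a subsphere of codimension two, and in a fixed strip we obtain the bound only along a sequence of heights. The case of surfaces remains open.

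The difficulty with lower bounds is that the transfer operator is far from normal, so that estimates for its singular values do not produce eigenvalues. We therefore look for \emph{complex} parameters at which the operator is almost a direct sum. The new generator $g$ is built so that, for closed geodesics of the form $\cdots g\gamma_{i+1}g\gamma_i\cdots$ with $\gamma_i\in\Gamma_0$, one derivative of the length detects exactly whether $\gamma_{i+p}=\gamma_i^{-1}$. Here $p$ is a large fixed integer. An imaginary displacement in this direction suppresses all other patterns. What survives at height $t$ is a collection of about $t^{\delta_0p/(p+3)}$ geodesics which no longer interact, and each of them contributes its own zeros.

The return to real parameters is a version of Herman's subharmonicity argument \cite{Her83}, combined with the idea behind Kiselman's minimum principle \cite{Kis78}. Plurisubharmonic functions were brought into resonance theory by Christiansen \cite{Chr05}. They were used in \cite{BCHP11} to count the resonances of generic asymptotically hyperbolic metrics in large discs. Our groups are modeled on the embeddings of trees into infinite-dimensional hyperbolic space in \cite{BIM05}.

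In Section~\ref{sec:groups} we construct the groups and a symbolic coding of their closed geodesics. Section~\ref{sec:var} contains the variation formula for the lengths (Proposition~\ref{prop:var}), on which everything else rests. In Section~\ref{sec:fact} we use it to find the zeros at complex parameters (Theorem~\ref{thm:zeros}). Section~\ref{sec:res} transfers these zeros to real parameters and to the Laplacian.

\section{Schottky groups and their zeta functions}\label{sec:groups}

\subsection{Twisted zeta functions}\label{sec:zeta}

By a \emph{Schottky group} we mean a group of orientation preserving isometries of $\Hy^{n+1}$, freely generated by at least two elements which pair half-spaces with mutually disjoint closures in $\overline{\Hy^{n+1}}$. For $\gamma\ne1$ let $\ell(\gamma)$ be the translation length. Let $D_\gamma$ be the derivative of the boundary map at the attracting fixed point. Given a homomorphism $\deg:\Gamma\to\Z$ and an angle $\phi$, we set
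\begin{equation}\label{eq:Z}
 Z(s;\phi):=\exp\Big(-\sum_{\{\gamma\}}\sum_{k\ge1}\frac1k\,\frac{e^{k(i\phi\deg\gamma-s\ell(\gamma))}}{\det(1-D_\gamma^k)}\Big)
 =\prod_{\{\gamma\}}\prod_{\alpha\in\mathbb N_0^n}\big(1-e^{i\phi\deg\gamma-s\ell(\gamma)}D_\gamma^\alpha\big)
\end{equation}
for large $\re s$. Here $\{\gamma\}$ runs over the primitive conjugacy classes, and $D_\gamma^\alpha$ is the monomial with exponent $\alpha$ in the eigenvalues of $D_\gamma$. The Selberg zeta function of $X=\Gamma\backslash\Hy^{n+1}$ is $Z_X(s)=Z(s;0)$.

\begin{prop}\label{prop:entire}
Suppose that the generators of a Schottky group depend real analytically on parameters near a compact set $\mathcal K\subset\R^k$. Then $Z$ extends holomorphically to all $s,\phi\in\C$ and all parameters in a complex neighborhood of $\mathcal K$. There it satisfies $\log|Z|\le C(1+|s|+|\phi|)^{n+1}$.
\end{prop}

\begin{proof}
For one group and $\phi=0$ this is proved in \cite[Section 3]{GLZ04}. There $Z$ is written as $\det(1-\cL)$, where $\cL$ is a finite sum of weighted composition operators on Bergman spaces. The maps involved send their complex domains into compact subsets, and this persists under small complex changes of the parameters. The twist multiplies the weights by constants, so all weights are bounded by $e^{C(1+|s|+|\phi|)}$. The same proof therefore applies locally in the parameters, and the local extensions agree.
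\end{proof}

We will also use the standard trace formula from the same source. Suppose $\Phi$ maps a ball in $\C^n$ holomorphically into the concentric ball of half the radius. Then $f\mapsto\wt\cdot f\circ\Phi$ has trace norm at most $C\sup|\wt|$ on the Bergman space. Its trace is $\wt(x)/\det(1-\Phi'(x))$, where $x$ is the fixed point of $\Phi$.

\subsection{A family of Schottky groups}

Let $\Gamma_0$ act on $\Hy^d\subset W:=\R^{d+1}$. The Lorentz form on $W$ is $\ip xy=x^TJy$ with $J=\operatorname{diag}(1,-1,\dots,-1)$. We may assume that $o:=(1,0,\dots,0)$ lies outside the closed half-spaces which define $\Gamma_0$. Put
\[
 P:=oo^T,\qquad |\gamma|:=\ip{\gamma o}{o}=\cosh d(o,\gamma o).
\]
Since $\Gamma_0$ is discrete and torsion free, $|\gamma|-1$ is bounded away from $0$ for $\gamma\neq1$. Hence
\begin{equation}\label{eq:disc}
 \|\gamma-1\|\le C(|\gamma|-1),\qquad \|{\wedge^2}\gamma\|\le C|\gamma|.
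\end{equation}
The second bound holds because $\gamma$ has only one singular value larger than $1$. By \cite{Sul79} we have $\#\{\gamma:|\gamma|\le R\}\asymp R^{\delta_0}$. In particular $\sum|\gamma|^{-\sigma}<\infty$ for $\sigma>\delta_0$.

Fix an integer $p\ge\max(3,\delta_0)$, and set
\[
 q:=p+2,\qquad Q:=4q+1,\qquad n:=(d+1)Q,\qquad \kappa:=\frac{p\,\delta_0}{p+3}.
\]
Let $\mu>0$ be small. Until the end of Section~\ref{sec:var}, all constants depend only on $\Gamma_0$ and $p$. Our parameters range over the polydisc
\[
 \mathcal P:=\{(\theta,\beta)\in\C^2:\ |\theta|<1,\ |\beta|<\mu\}.
\]
We define
\[
 \Lambda:=e^{\theta+\beta}/\mu,\qquad c_\mu:=\mu^{q+1},\qquad b:=e^{-\beta}(1+4c_\mu\theta),
\]
and, for $1\le j\le q$, the matrices
\begin{equation}\label{eq:head}
 G_j:=\begin{cases}e^{-\beta}P,& j<p,\\ e^{-\beta}P+c_\mu\theta I,& j=p,\\ e^{-\beta}(1+2c_\mu\theta)P,& j=p+1,\ p+2.\end{cases}
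\end{equation}

These matrices will be realized as matrix coefficients of the powers of an isometry. Define symmetric matrices $M_j$, $j\in\Z/Q\Z$, by
\[
 M_0:=2bP-J,\qquad M_{\pm j}:=b(\Lambda^j+\Lambda^{-j})P-\Lambda^jJG_j\quad(1\le j\le q),
\]
and $M_j:=0$ otherwise. Let $\mathcal M$ be the block circulant matrix on $\R^n=(\R^{d+1})^Q$ with blocks $M_{j-k}$. We have $b=1+O(\mu)$ and $G_j=bP+O(c_\mu)$, so $\mathcal M=I+O(\mu)$. The binomial series defines a symmetric square root $\mathcal M^{1/2}$, holomorphic on $\mathcal P$. It commutes with the cyclic shift $\Sigma$ of the $Q$ blocks.

Let $V:=\R\omega^+\oplus\R\omega^-\oplus\R^n$. We give it the Lorentz form for which $\omega^\pm$ are null vectors orthogonal to $\R^n$ with $\ip{\omega^+}{\omega^-}=1$, and which is minus the Euclidean form on $\R^n$. All forms are extended complex bilinearly, and $*$ denotes the corresponding adjoint. Define $g$ and $\iota:W\to V$ by
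\[
 g\omega^\pm:=\Lambda^{\pm1}\omega^\pm,\qquad g|_{\R^n}:=\Sigma,\qquad
 \iota x:=\sqrt b\,x_0(\omega^++\omega^-)+\mathcal M^{1/2}(x,0,\dots,0).
\]
Then $\iota^*\omega^\pm=\sqrt b\,o$, and for all $j\in\Z$
\begin{equation}\label{eq:markov}
 J\iota^*g^j\iota=b(\Lambda^j+\Lambda^{-j})P-M_j.
\end{equation}
For $j=0$ this says that $\iota$ is isometric. So $\Gamma_0$ acts on $V$ by the orthogonal maps
\[
 \hat\gamma:=1+\iota(\gamma-1)\iota^*.
\]

\begin{Def}
For real $(\theta,\beta)\in\mathcal P$, let $\Gamma_{\theta,\beta}$ be the group of isometries of $\Hy^{n+1}\subset V$ generated by $g$ and the $\hat\gamma$. Let $\deg$ be the exponent sum of $g$, and let $Z(s;\theta,\beta,\phi)$ be the twisted zeta function \eqref{eq:Z}.
\end{Def}

This is a Schottky group, isomorphic to $\Gamma_0*\Z$, when $\mu$ is small. Indeed, the half-spaces of $\Gamma_0$ extend to $\Hy^{n+1}$ by orthogonal projection. The boundary points $\omega^\pm$ project to $o$, so they stay uniformly away from these half-spaces. The map $g$ pairs two balls of radius $O(\mu^{1/2})$ around $\omega^\pm$, and it preserves orientation because $Q$ is odd.

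By \eqref{eq:markov}, the formula $G_j=\Lambda^{-j}\iota^*g^j\iota$ holds for $1\le j\le q$. We take it as the definition of $G_j$ for $j>q$.

\begin{lem}\label{lem:G}
The $G_j$ are self-adjoint for the Lorentz form. Uniformly in $j\ge1$ and on $\frac34\mathcal P$, we have $G_j=P+O(\mu)$ and
\begin{align}
 \partial_\theta G_j&=c_\mu\big(\mathbf 1_{j=p}\,I+2\cdot\mathbf 1_{j>p}\,G_{j-p}\big)+2c_\mu\mathbf 1_{j>q}\,(P+O(\mu)),\label{eq:dGt}\\
 \partial_\beta G_j&=-G_j+\mathbf 1_{j\ge2}\,O(\mu).\label{eq:dGb}
\end{align}
\end{lem}

\begin{proof}
The matrices $JG_j$ are symmetric by \eqref{eq:markov}. For $j\le q$ the formulas are read off from \eqref{eq:head}, since $G_1=G_2=e^{-\beta}P$. Let $j>q$. As $M_j=0$ for $q<j\le3q$, equation \eqref{eq:markov} gives $G_j=bP+O(\mu^{2q+2})$ on $\mathcal P$. By Cauchy's estimates, $\partial_\theta G_j=4c_\mu(P+O(\mu))$ and $\partial_\beta G_j=-G_j+O(\mu)$.
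\end{proof}

\subsection{Symbolic coding}

A \emph{symbol} is a pair $(\nu,\gamma)$, consisting of a \emph{sign} $\nu=\pm$ and a \emph{letter} $\gamma\in\Gamma_0$. A sequence of symbols $(\nu_i,\gamma_i)$ is \emph{admissible} if $\gamma_i\ne1$ whenever $\nu_i\ne\nu_{i-1}$. A \emph{closed word} $w$ of period $N$ is an admissible $N$-periodic sequence. It represents the element $g^{\nu_N}\hat\gamma_N\cdots g^{\nu_1}\hat\gamma_1$. Up to shift, closed words correspond bijectively to the conjugacy classes which do not meet $\Gamma_0$.

We write $N_-$ for the number of negative signs in a period, so that $\deg w=N-2N_-$. The word is \emph{positive} if $N_-=0$. Sums and products over $i$ run over one period unless a range is given.

On the complexified boundary sphere we use the two charts given by the null vectors
\[
 \xi^\pm(x):=\omega^\pm+x+\tfrac12(x\cdot x)\,\omega^\mp,\qquad x\in\C^n.
\]

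\begin{lem}\label{lem:maps}
There is a ball $\B\subset\C^n$, centered at $0$ and of radius $O(\mu)$, with the following property. If the symbol $(\nu,\gamma)$ may follow the sign $\nu'$, then for $x\in\B$ and parameters in $\mathcal P$,
\[
 g^\nu\hat\gamma\,\xi^{\nu'}(x)=\Lambda\,\rho(x)\,\xi^\nu(\Phi(x)),\qquad
 \rho(x)=\mathbf 1_{\nu=\nu'}+(|\gamma|-1)(1+O(\mu)).
\]
Here $\rho$ and $\Phi$ are holomorphic in all variables and $\Phi(\B)\subset\frac12\B$. The Lipschitz constants of $\Phi$ and $\log\rho$ on $\B$ are at most $(4|\gamma|)^{-1}$ and $C$ respectively.
\end{lem}

\begin{proof}
The left side is a null vector. So the identity holds with
\[
 \rho(x)=\ip{\hat\gamma\xi^{\nu'}(x)}{\omega^{-\nu}},\qquad \Phi(x)=\frac{\Sigma^{\nu}\big(\hat\gamma\xi^{\nu'}(x)\big)_\perp}{\Lambda\rho(x)},
\]
where $\perp$ denotes the component in $\C^n$. Since $\iota^*\xi^{\nu'}(x)=o+O(\mu+|x|)$, the bound \eqref{eq:disc} gives $\rho=\mathbf 1_{\nu=\nu'}+(|\gamma|-1)(1+O(\mu+|x|))$. By admissibility, $|\rho|\asymp|\gamma|$ for small $x$. Hence $|\Phi(x)|\le C\mu$ there, and we take $\B$ of radius $3C\mu$.

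The bound for $\log\rho$ follows from $|\nabla\rho|\le C|\gamma|$. Finally, $\Lambda\rho(x)\rho(y)(\Phi(x)-\Phi(y))$ consists of components of $\hat\gamma\xi^{\nu'}(x)\wedge\hat\gamma\xi^{\nu'}(y)$. By \eqref{eq:disc} this has norm $O(|\gamma||x-y|)$. So $\Phi$ has Lipschitz constant $O(\mu/|\gamma|)$.
\end{proof}

A closed word thus determines maps $\Phi_i$ and a unique periodic orbit $x_{i+1}=\Phi_i(x_i)$ in $\B$. With $\rho_i:=\rho(x_i)$ for the $i$-th symbol, we put
\[
 \ell(w):=N(\theta+\beta-\log\mu)+\sum_i\log\rho_i,\qquad D_w:=(\Phi_N\circ\dots\circ\Phi_1)'(x_1).
\]
These are holomorphic on $\mathcal P$, and for real parameters they are the quantities in \eqref{eq:Z}. Moreover $\|D_w\|\le\frac14$, $\im\ell(w)=O(N)$ and
\begin{equation}\label{eq:reell}
 \re\ell(w)=\sum_i\log|\gamma_i|+N\big(\log(1/\mu)+O(1)\big).
\end{equation}
The data of the classes in $\Gamma_0$ do not depend on the parameters. By analytic continuation, \eqref{eq:Z} therefore represents $Z$ at complex parameters too, when $\re s$ is large.

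Given $\sigma>\delta_0$, it follows from \eqref{eq:reell} that
\begin{equation}\label{eq:conv}
 \sum_we^{-\sigma\re\ell(w)}\le\sum_{N\ge1}\Big(2(C\mu)^\sigma\sum_{\gamma\in\Gamma_0}|\gamma|^{-\sigma}\Big)^N\le1
\end{equation}
once $\mu$ is small enough. In particular $\delta(\Gamma_{\theta,\beta})\to\delta_0$ as $\mu\to0$, uniformly in the real parameters.

\section{Variation formula for the lengths}\label{sec:var}

For a closed word we introduce the nonnegative numbers
\[
 \mathsf g_i:=\frac{|\gamma_i\gamma_{i-p}|-1}{|\gamma_{i-p}|\,|\gamma_{i-p+1}|\cdots|\gamma_i|},\qquad
 \mathsf p_i:=\frac{|\gamma_i|-1}{|\gamma_{i-q}|\,|\gamma_{i-q+1}|\cdots|\gamma_i|}.
\]
Note that $\mathsf g_i$ vanishes if and only if $\gamma_i=\gamma_{i-p}^{-1}$.

\begin{prop}\label{prop:var}
For every closed word $w$ we have, on $\frac34\mathcal P$,
\begin{align*}
 \partial_\theta\ell(w)&=N+c_\mu(1+O(\mu))\sum_i(\mathsf g_i+2\mathsf p_i)+O(\mu N_-),\\
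 \partial_\beta\ell(w)&=(1+O(\mu))\sum_i|\gamma_i|^{-1}+O(N_-).
\end{align*}
\end{prop}

The essential point is that for positive words the errors are relative. The term $N$ in the first formula is exact.

\begin{proof}
\emph{Reduction to positive words.} Let $w^+$ be obtained from $w$ by making all signs positive. We compare the terms $\log\rho_i$ of the two words, using Lemma~\ref{lem:maps}. If $\nu_i$ or $\nu_{i-1}$ is negative, they differ by a constant independent of the parameters, plus $O(\mu)$. If $\nu_i=\dots=\nu_{i-k}=+$ with $k\ge1$, the two points $x_i$ are at distance $O(4^{-k}\mu)$, and so are the two logarithms. Hence $\ell(w)-\ell(w^+)$ is a constant plus $O(\mu N_-)$ on $\mathcal P$. By Cauchy's estimates it suffices to treat positive words. If all letters are trivial, then $\ell=N\log\Lambda$ and the claim is clear. So assume that some letter is nontrivial.

\emph{A recursion in $W$.} Define $a_i$ for $i\in\Z$ by $a_0=1$ and $a_{i+1}=\rho_ia_i$. Set
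\[
 \xi_i:=a_i\xi^+(x_i),\qquad v_i:=\iota^*\xi_i=a_i(o+O(\mu)),\qquad u_i:=(\gamma_i-1)v_i.
\]
Then $\xi_{i+1}=\Lambda^{-1}g(\xi_i+\iota u_i)$. Also $u_{i+N}=e^{\tilde\ell}u_i$, where $\tilde\ell:=\ell-N\log\Lambda$.

By Lemma~\ref{lem:maps}, $|\rho_i|-1\ge\frac12(|\gamma_i|-1)$. Hence $\xi_i\to0$ exponentially as $i\to-\infty$, and $\|u_i\|\le C(|a_{i+1}|-|a_i|)$. The powers of $\Lambda^{-1}g$ are bounded, so we may iterate the recursion and obtain
\begin{equation}\label{eq:rec}
 v_i=\sum_{j\ge1}G_ju_{i-j}.
\end{equation}
We also have $a_{i+1}-a_i=\sqrt b\,\ip{u_i}{o}$. Telescoping gives
\begin{equation}\label{eq:tele}
 \sum_{k<i}\|u_k\|\le C|a_i|,\qquad \sum_{k<i}(P+O(\mu))\,u_k=a_i(o+O(\mu)).
\end{equation}

Apply the same construction to the positive word with letters $\gamma_{-i}^{-1}$, and reverse the indices. This gives $a_i'$, $v_i'$, $u_i'$ with
\[
 v_i'=\sum_{j\ge1}G_ju'_{i+j}=a_i'(o+O(\mu)),\qquad u_i'=(\gamma_i^{-1}-1)v_i',\qquad a'_{i-1}=a_i'|\gamma_i|(1+O(\mu)).
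\]
The analog of \eqref{eq:tele} holds for the sums over $k>i$.

\emph{The first variation.} For a sequence $f_k\in W\otimes\C$ which decays exponentially as $k\to-\infty$, put
\[
 F_i(f):=\sum_{k<i\le m}\ip{G_{m-k}f_k}{u_m'}.
\]
Since the $G_j$ are self-adjoint,
\begin{equation}\label{eq:flux}
 F_{i+1}(f)-F_i(f)=\Big\langle f_i-(\gamma_i-1)\sum_{j\ge1}G_jf_{i-j},\ v_i'\Big\rangle.
\end{equation}
By \eqref{eq:rec}, $F_i(u)$ does not depend on $i$. By \eqref{eq:tele} it equals $a_ia'_{i-1}(1+O(\mu))$, so it is not zero. We rescale the primed quantities so that $F_i(u)=1$. The constancy of $F_i(u)$ then forces $u'_{i+N}=e^{-\tilde\ell}u'_i$, and we have
\begin{equation}\label{eq:aa}
 a_ka_i'=\frac{1+O(\mu)}{|\gamma_k|\cdots|\gamma_i|}\qquad\text{for }0\le i-k\le q.
\end{equation}

Let a dot denote the derivative with respect to $\theta$ or $\beta$. Differentiating $u_i=(\gamma_i-1)\sum_jG_ju_{i-j}$ and using \eqref{eq:flux}, we find
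\[
 F_{i+1}(\dot u)-F_i(\dot u)=\sum_{j\ge1}\ip{\dot G_ju_{i-j}}{u_i'}.
\]
On the other hand $\dot u_{i+N}=e^{\tilde\ell}(\dot u_i+\dot{\tilde\ell}u_i)$, so $F_{i+N}(\dot u)=F_i(\dot u)+\dot{\tilde\ell}$. Both derivatives of $\log\Lambda$ are equal to $1$. Therefore
\begin{equation}\label{eq:first}
 \dot\ell=N+\sum_i\sum_{j\ge1}\ip{\dot G_ju_{i-j}}{u_i'}.
\end{equation}

\emph{The derivative in $\theta$.} Insert \eqref{eq:dGt} into \eqref{eq:first}. By \eqref{eq:rec}, the first part of \eqref{eq:dGt} contributes $c_\mu$ times
\[
 \sum_i\big(\ip{u_{i-p}}{u_i'}+2\ip{v_{i-p}}{u_i'}\big).
\]
For each $j$ the expression $\ip{G_ju_{i-p-j}}{u_i'}$ is $N$-periodic in $i$. Replacing $i$ by $i+j$ and summing over $j$ shows that $\sum_i\ip{v_{i-p}}{u_i'}=\sum_i\ip{u_{i-p}}{v_i'}$. The sum above is thus equal to
\[
 \sum_i\big(\ip{v_{i-p}+u_{i-p}}{v_i'+u_i'}-\ip{v_{i-p}}{v_i'}\big)=\sum_i\ip{(\gamma_i\gamma_{i-p}-1)v_{i-p}}{v_i'}.
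\]
By \eqref{eq:disc} and \eqref{eq:aa}, the $i$-th term on the right is $\mathsf g_i(1+O(\mu))$. By \eqref{eq:tele}, the second part of \eqref{eq:dGt} contributes
\[
 2c_\mu\sum_ia_{i-q}a_i'(|\gamma_i|-1)(1+O(\mu))=2c_\mu\sum_i\mathsf p_i(1+O(\mu)).
\]

\emph{The derivative in $\beta$.} We have
\[
 \sum_{j\ge1}\ip{G_ju_{i-j}}{u_i'}=F_i(u)-\sum_{k<i<m}\ip{G_{m-k}u_k}{u_m'}=1-a_ia_i'(1+O(\mu)).
\]
For each $i$, the error term in \eqref{eq:dGb} contributes $O(\mu|a_{i-1}|\,\|u_i'\|)=O(\mu|\gamma_{i-1}|^{-1})$. The second formula now follows from \eqref{eq:first} and \eqref{eq:aa}.
\end{proof}

\section{Approximate factorization of the zeta function}\label{sec:fact}

From now on $\mu$ is fixed. It is so small that the results above apply, and that \eqref{eq:conv} holds for $\sigma=\delta_0+1$. Constants may depend on $\mu$, but not on the height $t$, which is assumed to be large. Let
\[
 \mathcal U:=(-\tfrac12,\tfrac12)\times(-\tfrac\mu2,\tfrac\mu2)\times\R/2\pi\Z
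\]
be the set of real parameters $(\theta,\beta,\phi)$. We use the notation
\[
 \lambda:=\frac{\log t}{q+1},\qquad\eta:=e^{q\lambda}=te^{-\lambda},
\]
and the fixed numbers
\[
 K:=6q+7,\qquad B:=2K(6p+5),\qquad S:=8q(q+1)B.
\]
Finally, choose $C_S$ such that
\begin{equation}\label{eq:CS}
 Sy+\tfrac13e^{-y}+C_S-1\ge\tfrac S2|y|\qquad\text{for all }y\in\R.
\end{equation}

\subsection{A complex line of parameters}

Let $\Omega:=\{\zeta=\zeta_1+i\zeta_2:\ |\zeta|<\log t,\ \zeta_2>0\}$. Given a base point $(\theta_0,\beta_0,\phi_0)\in\mathcal U$ and $\zeta\in\overline\Omega$, we put
\begin{equation}\label{eq:line}
 \theta=\theta_0-\frac{\eta}{t}\zeta,\qquad\beta=\beta_0-\frac{e^\lambda}{t}\zeta,\qquad\phi=\phi_0-(\eta+S\lambda-C_S)\zeta,
\end{equation}
and
\[
 Z_\zeta(s):=Z(s-iS\zeta;\theta,\beta,\phi).
\]
The displacement of $(\theta,\beta)$ tends to zero as $t\to\infty$, so Propositions~\ref{prop:entire} and~\ref{prop:var} apply. All estimates below are uniform in the base point. In $Z_\zeta(s)$, a closed word carries the \emph{weight}
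\[
 \wt:=\exp\big(i\phi\deg w-(s-iS\zeta)\ell(w)\big).
\]
We write $y(\gamma):=\log|\gamma|-\lambda$.

\begin{lem}\label{lem:weight}
Let $s=\sigma+i\tau$ with $|\tau-t|\le\log^3t$, and let $\zeta\in\overline\Omega$. Then $\log|\wt|=-\sigma\re\ell-\zeta_2\Psi$, where
\begin{equation}\label{eq:Psi}
 \Psi\ge\sum_i\Big(\frac S2|y(\gamma_i)|+\frac{c_\mu}3\,\eta\,\mathsf g_i\Big)+\eta N_-\ge0.
\end{equation}
Suppose in addition that the word is positive, and that $\gamma_i=\gamma_{i-p}^{-1}$ and $0\le y(\gamma_i)\le C_1$ for all $i$. Then $\Psi\le CN$, with $C$ depending on $C_1$.
\end{lem}

\begin{proof}
The length is real for real $\zeta$. Integrating along the vertical segment from $\zeta_1$ to $\zeta$ gives $\im\ell=-\zeta_2\,\mathcal I/t$. Here $\mathcal I$ is the mean of $\re(\eta\,\partial_\theta\ell+e^\lambda\partial_\beta\ell)$ over the segment. So the formula for $\log|\wt|$ holds with
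\[
 \Psi=S\re\ell-(\eta+S\lambda-C_S)(N-2N_-)+\frac{\tau-S\zeta_1}{t}\,\mathcal I.
\]
The factor in front of $\mathcal I$ is $1+o(1/\eta)$. By Proposition~\ref{prop:var},
\[
 \mathcal I\ge\eta N+\frac{c_\mu\eta}2\sum_i\mathsf g_i+\frac12\sum_ie^{-y(\gamma_i)}-\Big(\frac\eta2+Ce^\lambda\Big)N_-.
\]
The two terms $\eta N$ in $\Psi$ cancel up to $o(N)$. Since $\re\ell\ge\sum_i\log|\gamma_i|$ by \eqref{eq:reell}, we obtain
\[
 \Psi\ge\sum_i\Big(Sy(\gamma_i)+\frac13e^{-y(\gamma_i)}+C_S-1+\frac{c_\mu}3\eta\,\mathsf g_i\Big)+\eta N_-.
\]
Now \eqref{eq:Psi} follows from \eqref{eq:CS}.

Under the additional assumptions, $\mathsf g_i=0$, $\eta\,\mathsf p_i\le1$ and $e^\lambda/|\gamma_i|\le1$. Hence $\mathcal I=\eta N+O(N)$ and $\re\ell=\lambda N+O(N)$, which gives $\Psi=O(N)$.
\end{proof}

A class in $\Gamma_0$ has a weight of modulus $e^{-(\sigma+S\zeta_2)\ell}$. Together with \eqref{eq:conv}, the lemma shows that the series in \eqref{eq:Z} converges absolutely for $\sigma\ge\delta_0+1$, and that
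\begin{equation}\label{eq:right}
 \big|\log|Z_\zeta(\sigma+i\tau)|\big|\le C\qquad\text{for }\sigma\ge\delta_0+1,\ |\tau-t|\le\log^3t,\ \zeta\in\overline\Omega.
\end{equation}

\subsection{The first return operator}

In this subsection $\zeta=i$, and $s$ lies in the rectangle
\[
 \mathcal R:=\{-\tfrac14\le\sigma\le\delta_0+2,\ |\tau-t|\le1\}.
\]

\begin{Def}
A letter $\gamma$ is \emph{good} if $|y(\gamma)|\le\lambda/(2q)$. A position $i$ in a sequence of symbols is \emph{defective} in each of the following cases:
\begin{enumerate}
\item[(a)] $\nu_i=-$;
\item[(b)] $\gamma_i$ is not good;
\item[(c)] $\gamma_{i-p},\dots,\gamma_i$ are all good and $\gamma_i\neq\gamma_{i-p}^{-1}$.
\end{enumerate}
We put $\mathsf d_i=1$ at defective positions and $\mathsf d_i=0$ elsewhere.
\end{Def}

There are at most $t$ good letters, because $p\ge\delta_0$.

\begin{lem}\label{lem:major}
There is a function $\mathsf m:\Gamma_0\to(0,\infty)$ with $\sum_\gamma\mathsf m(\gamma)\le t/2$ and $\mathsf m(\gamma)\le C|\gamma|^{1/4}$, such that for every closed word and every $s\in\mathcal R$,
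\[
 |\wt|\le\prod_i\mathsf m(\gamma_i)\,t^{-B\mathsf d_i}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:reell}, $e^{-\sigma\re\ell}\le\prod_iC|\gamma_i|^{1/4}$. Take $\mathsf m(\gamma):=C|\gamma|^{1/4}e^{-S|y(\gamma)|/4}$. Then
\[
 \mathsf m(\gamma)\le Ce^{(\delta_0+5/4)\lambda}|\gamma|^{-\delta_0-1},
\]
and the sum of these numbers is $o(t)$.

The remaining terms in \eqref{eq:Psi} supply a factor $t^{-B}$ at each defective position. In case (a) we have the factor $e^{-\eta}$. In case (b) we have $e^{-S|y(\gamma_i)|/4}\le e^{-S\lambda/(8q)}=t^{-B}$. In case (c) we have the factor $e^{-c_\mu\eta\mathsf g_i/3}$, where
\[
 \eta\,\mathsf g_i\ge c\exp\Big(q\lambda-(p+1)\Big(1+\frac1{2q}\Big)\lambda\Big)\ge ce^{\lambda/2}.\qedhere
\]
\end{proof}

\begin{Def}
A \emph{state} is a string of $K$ symbols with positive signs and good letters, in which letters at distance $p$ are inverse to each other. A position in a sequence is \emph{marked} if the $K$ symbols ending there form a state.

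A \emph{branch} from the state $\cc$ to the state $\cc'$ is a nonempty string $\bb$ with the following properties. The concatenation $\cc\bb$ is admissible and ends with $\cc'$, and no position of $\bb$ except the last is marked in $\cc\bb$. The branch is \emph{regular} if it consists of the one symbol which continues the pattern of $\cc$.
\end{Def}

There are at most $t^p$ states. The regular branches define a permutation of the states whose order divides $2p$.

Any $K$ consecutive non-defective positions form a state. This has two consequences:
\begin{itemize}
\item A closed word of period $N$ without marked positions has at least $N/K$ defective positions per period.
\item An irregular branch of length $m$ begins with a defective position, and it has at least $m/(2K)$ defective positions in all.
\end{itemize}
For a branch $\bb$ let
\[
 \mathsf M(\bb):=2\prod_{i\in\bb}\mathsf m(\gamma_i)\,t^{-B\mathsf d_i},
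\]
where $\mathsf d_i$ is computed in $\cc\bb$. Then $\mathsf M(\bb)\le t$ for regular branches. Summing over all irregular branches from all states, we get
\begin{equation}\label{eq:irr}
 \sum_{\bb\text{ irregular}}\mathsf M(\bb)\le2t^p\sum_{m\ge1}t^{(1-B/(2K))m}\le Ct^{-5p-4}.
\end{equation}

Each state $\cc$ extends to a closed word of period $2p$. Let $x_\cc\in\frac12\B$ be the point of its periodic orbit at the end of $\cc$, and let $\B_\cc$ be the ball of radius $t^{-2}$ around $x_\cc$. Composing the maps of Lemma~\ref{lem:maps} along a branch $\bb$ from $\cc$ to $\cc'$ gives a map $\Phi_\bb$. Multiplying the factors $e^{i\phi\nu}(\Lambda\rho)^{-s-S}$ along the branch gives a holomorphic function $\wt_\bb$ on $\B_\cc$.

The map $\Phi_\bb$ contracts by a factor $\frac14$ at least. The points $\Phi_\bb(x_\cc)$ and $x_{\cc'}$ are both images of points of $\B$ under the last $K-1$ symbols of $\cc'$. So they are at distance at most $e^{-(K-1)\lambda/2}=t^{-3}$. Hence $\Phi_\bb$ maps $\B_\cc$ into the ball concentric with $\B_{\cc'}$ of half the radius. Also, $\log\wt_\bb$ varies by $O(|s|t^{-2})=O(1/t)$ on $\B_\cc$.

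On the direct sum of the Bergman spaces of the balls $\B_\cc$ we define
\[
 (\cL f)_\cc:=\sum_{\bb:\,\cc\to\cc'}\wt_\bb\cdot f_{\cc'}\circ\Phi_\bb.
\]
We split $\cL=\cL_0+\cL_1$ into the contributions of the regular and the irregular branches.

\begin{lem}\label{lem:L}
The operator $\cL$ is a holomorphic family of trace class operators for $s\in\mathcal R$, and $\det(1-\cL)$ has the same zeros in $\mathcal R$ as $Z_i$. For each $s$ one can multiply the norms on the summands by positive constants so that
\[
 \|\cL_0\|\le Ct,\qquad\|\cL_1\|_{\rm tr}\le Ct^{-5p-4}.
\]
\end{lem}

\begin{proof}
A closed chain of branches defines a closed word. Its weight is the product of the values of the $\wt_\bb$ along the periodic orbit. Each $|\wt_\bb|$ varies by less than a factor $2$. So Lemma~\ref{lem:major} gives
\[
 \prod_\bb\frac{\sup|\wt_\bb|}{\mathsf M(\bb)}\le1
\]
for every closed chain. Let $H(\cc)$ be the supremum of this product over all chains starting at $\cc$, including the empty one. Any two states are joined by a chain, so every chain can be closed up by one of finitely many fixed chains. Thus $1\le H(\cc)<\infty$, uniformly in $s\in\mathcal R$ for fixed $t$. By construction,
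\[
 \sup|\wt_\bb|\,\frac{H(\cc')}{H(\cc)}\le\mathsf M(\bb)\qquad\text{for }\bb:\cc\to\cc'.
\]
Divide the norm on the summand $\cc$ by $H(\cc)$. Then the term $\bb$ of $\cL$ has trace norm at most $C\mathsf M(\bb)$. The operator $\cL_0$ is a weighted permutation of the summands, so $\|\cL_0\|\le Ct$. The bound for $\cL_1$, and the uniform convergence of the sum defining $\cL$, follow from \eqref{eq:irr}.

For $\sigma\ge\delta_0+1$, the trace formula identifies $\det(1-\cL)$ with the part of \eqref{eq:Z} that comes from closed words with a marked position. The rest of the series in \eqref{eq:Z} converges absolutely and uniformly on all of $\mathcal R$. Indeed, the classes in $\Gamma_0$ have weights of modulus $e^{-(\sigma+S)\ell}$. The unmarked words of period $N$ have total weight at most $t^{(1-B/K)N}$, by Lemma~\ref{lem:major}. By analytic continuation, $Z_i$ is $\det(1-\cL)$ times a holomorphic function without zeros on $\mathcal R$.
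\end{proof}

\subsection{Zeros at the complex parameter}

By the trace formula, $\det(1-\cL_0)$ is a product over the cycles of the permutation of the states. Each factor is the zeta function $\prod_\alpha(1-\wt D_w^\alpha)$ of a single closed word. We now show that $\cL_1$ does not change the number of zeros.

\begin{thm}\label{thm:zeros}
There is a constant $c>0$ with the following property. For every $r\in(0,\frac18]$ and all sufficiently large $t$, the function $Z_i$ has at least $c\,t^\kappa$ zeros in the disc $|s-it|<r$.
\end{thm}

\begin{proof}
For a state $\cc$, let $\wt_\cc(s)$ and $\ell_\cc$ be the weight and the length of its closed word of period $2p$. The operator $\cL_0^{2p}$ is block diagonal. Its block $T_\cc$ has the form $f\mapsto\wt\cdot f\circ\Phi$, where $\Phi(x_\cc)=x_\cc$ and $\wt(x_\cc)=\wt_\cc$.

The Lipschitz constant of $\Phi$ is at most $\prod_i|\gamma_i|^{-1}$, while $\sup|\wt|\le C\prod_i|\gamma_i|^{1/4}$. Hence $T_\cc$ has norm at most $\frac12$ on the invariant hyperplane $\{f(x_\cc)=0\}$. On the quotient it acts as the scalar $\wt_\cc$. Since $\|T_\cc\|\le Ct^{2p}$, we get
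\[
 \|(1-T_\cc)^{-1}\|\le Ct^{2p}\big(1+|1-\wt_\cc|^{-1}\big).
\]

We have $\wt_\cc(s)=\wt_\cc(it)e^{-(s-it)\ell_\cc}$ with $|\ell_\cc|\asymp\lambda$. So the functions $1-\wt_\cc$ have altogether at most $t^{p+1}$ zeros in $|s-it|\le1$. Choose a circle $|s-it|=r'$, with $r/2<r'<r$, at distance at least $t^{-p-2}$ from all of them. On this circle $|1-\wt_\cc|\ge ct^{-p-2}$ for all $\cc$. From
\[
 (1-\cL_0)^{-1}=\sum_{j=0}^{2p-1}\cL_0^j\,(1-\cL_0^{2p})^{-1}
\]
we obtain $\|(1-\cL_0)^{-1}\|\le Ct^{5p+2}$ there, in the norms of Lemma~\ref{lem:L}. Therefore $\det(1-\cL_0-x\cL_1)$ does not vanish on the circle for any $x\in[0,1]$. By the argument principle, $Z_i$ and $\det(1-\cL_0)$ have the same number of zeros inside it.

Choose $C_1$ such that at least $ce^{\delta_0\lambda}$ letters satisfy $0\le y(\gamma)\le C_1$. The first $p$ letters of a state can be chosen freely, and $|\gamma^{-1}|=|\gamma|$. So the states made of these letters form at least $ce^{p\delta_0\lambda}=ct^\kappa$ cycles. For the primitive closed word of such a cycle, Lemma~\ref{lem:weight} gives $\log|\wt(it)|=O(1)$. As $|\ell|\ge\lambda$, the factor $1-\wt(s)$ of $\det(1-\cL_0)$ has a zero within distance $C/\lambda<r/2$ of $it$.
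\end{proof}

\section{Application to resonances}\label{sec:res}

\subsection{Return to real parameters}

\begin{Def}
A real parameter $(\theta,\beta,\phi)$ is \emph{$(A,t)$-rich} if $Z(\,\cdot\,;\theta,\beta,\phi)$ has at least $t^\kappa/\log t$ zeros in the box
\[
 \{\re s>-A,\ |\im s-t|<2\log^3t\}.
\]
\end{Def}

By Hurwitz's theorem this is an open condition on the parameter. We normalize the Lebesgue measure on $\mathcal U$ to have mass one.

\begin{prop}\label{prop:rich}
Fix $r\in(0,\frac18]$. For large $t$ and $2r<A\le\sqrt{\log t}$, the set of $(A,t)$-rich parameters in $\mathcal U$ has measure at least
\[
 \frac{A-2r}{A+\delta_0+2}-\frac C{\log t}.
\]
\end{prop}

\begin{proof}
Fix a base point and put $L:=A+\delta_0+2$. Let $E\subset\partial\Omega$ consist of the semicircle and of those real $\zeta$ for which the parameter \eqref{eq:line} is $(A,t)$-rich. Let $h$ be the holomorphic function on $\Omega$ whose real part is the harmonic measure of $E$, normalized so that $h(i)$ is real. We claim that
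\begin{equation}\label{eq:claim}
 h(i)>\frac{A-2r}{L}.
\end{equation}

Suppose that this fails, and consider
\[
 U(\zeta):=\frac1{2\pi}\int_0^{2\pi}\log\big|Z_\zeta\big(\delta_0+2+it+Lh(\zeta)+Le^{i\alpha}\big)\big|\,d\alpha.
\]
This function is subharmonic on $\Omega$. It is the mean of $\log|Z_\zeta|$ over a circle of radius $L$ whose leftmost point has real part $-A+L\re h(\zeta)$.

At $\zeta=i$ the circle encloses the disc $|s-it|<2r$. We apply Jensen's formula, using \eqref{eq:right} at the center. Each zero provided by Theorem~\ref{thm:zeros} contributes at least $\log(L/(L-r))\ge r/L$. Hence
\begin{equation}\label{eq:Ui}
 U(i)\ge\frac{c\,r\,t^\kappa}{L}-C.
\end{equation}

To bound $U$ from above, we compare it with the harmonic function $\re\cos h$. Since $0\le\re h\le1$, this function is at least $\frac12\cosh(\im h)$. By Proposition~\ref{prop:entire}, $U\le C(t+L|h|)^{n+1}$. So $U-\re\cos h$ is bounded above on $\Omega$, and it is negative wherever $|\im h|\ge\log^2t$.

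At almost every boundary point, $h$ has a finite nontangential limit with real part $\mathbf 1_E$. Consider such a point with $|\im h|\le\log^2t$. The circle then lies in the region $|\im s-t|\le\log^3t$, and there are two cases.
\begin{itemize}
\item If the point belongs to $E$, the circle lies in $\re s\ge\delta_0+2$. So $U\le C$ by \eqref{eq:right}.
\item Otherwise the parameter is real and not rich. The circle has its center on $\re s=\delta_0+2$ and encloses fewer than $t^\kappa/\log t$ zeros. By \eqref{eq:right} they are at distance at least $1$ from the center. Jensen's formula gives $U\le C+t^\kappa\log L/\log t$.
\end{itemize}
The circle mean is upper semicontinuous as a function of $(\zeta,h)$, so these estimates bound the nontangential upper limits of $U$. The maximum principle, applied to $U-\re\cos h$, now gives
\[
 U(i)\le C+\frac{t^\kappa\log L}{\log t}.
\]
Since $L\le2\sqrt{\log t}$, this contradicts \eqref{eq:Ui} for large $t$. This proves \eqref{eq:claim}.

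Seen from $i$, the semicircle has harmonic measure $O(1/\log t)$. So the rich real points have harmonic measure at least $(A-2r)/L-C/\log t$. We integrate this inequality over the base point. For each real $\zeta$, the map \eqref{eq:line} is a translation. It preserves $\mathcal U$ up to a set of measure $O(e^{-\lambda}\log t)$. Fubini's theorem completes the proof.
\end{proof}

Let $\cN^{\rm tw}(A,T)$ be the number of zeros of $Z(\,\cdot\,;\theta,\beta,\phi)$ with $\re s>-A$ and $1\le\im s\le T$.

\begin{thm}\label{thm:twisted}
Let $\kappa'<\kappa$.
\begin{enumerate}
\item[(i)] Let $A>0$. The parameters in $\mathcal U$ for which $\cN^{\rm tw}(A,T)\ge T^{1+\kappa'}$ for arbitrarily large $T$ form a set of measure at least $A/(A+\delta_0+2)$.
\item[(ii)] For almost every parameter, $\cN^{\rm tw}((\log\log T)^2-1,T)\ge T^{1+\kappa'}$ for all sufficiently large $T$.
\end{enumerate}
\end{thm}

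\begin{proof}
For a given parameter, let $f_{A,R}$ be the proportion of those $t\in[R,2R]$ for which it is $(A,t)$-rich. A fixed zero lies in the box belonging to $t$ only for a set of such $t$ of measure $O(\log^3R)$. Therefore
\begin{equation}\label{eq:count}
 \cN^{\rm tw}(A,3R)\ge c\,f_{A,R}\,\frac{R^{1+\kappa}}{\log^4R}.
\end{equation}

Fix $A$ and a small $r$. By Proposition~\ref{prop:rich}, the mean of $f_{A,R}$ over $\mathcal U$ is at least $(A-2r)/(A+\delta_0+2)-o(1)$. Since $f_{A,R}\le1$, the same lower bound holds for the measure of the set $\{f_{A,R}\ge1/\log R\}$. The parameters which lie in this set for infinitely many integers $R$ thus have measure at least $(A-2r)/(A+\delta_0+2)$. Part (i) follows from \eqref{eq:count} on letting $r\to0$.

For (ii), choose $a>1$ with $(1+\kappa)/a>1+\kappa'$. Let $R_j:=\exp(a^j)$ and $A_j:=j^{3/2}$. By Proposition~\ref{prop:rich}, the mean of $1-f_{A_j,R_j}$ is $O(j^{-3/2})$. By the Borel--Cantelli lemma, almost every parameter satisfies $f_{A_j,R_j}\ge\frac12$ for all large $j$. If $3R_j\le T<3R_{j+1}$ and $j$ is large, then $R_j\ge(T/3)^{1/a}$ and $A_j\le(\log\log T)^2-1$. So \eqref{eq:count} gives the claim.
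\end{proof}

\subsection{Resonances of the Laplacian}

It remains to remove the twist. We do this by realizing the character as a rotation in two additional dimensions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $p$ so large that $\kappa>\delta_0-\varepsilon/2$. Then choose $\mu$ so small that $\delta(\Gamma_{\theta,\beta})\le\delta_0+\varepsilon/2$ for all parameters. For $(\theta,\beta,\phi)\in\mathcal U$, let $\gamma\in\Gamma_{\theta,\beta}$ act on $V\oplus\R^2$ as the direct sum of $\gamma$ and the rotation by the angle $\phi\deg\gamma$. This defines a Schottky group of $\Hy^{n+3}$ with the same limit set as $\Gamma_{\theta,\beta}$. Let $X$ be the quotient.

The lengths are unchanged, and $D_\gamma$ acquires the two additional eigenvalues $e^{-\ell(\gamma)\pm i\phi\deg\gamma}$. The product in \eqref{eq:Z} therefore gives the factorization
\[
 Z_X(s)=\prod_{j,k\ge0}Z\big(s+j+k;\theta,\beta,(j-k)\phi\big).
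\]
The factors are entire by Proposition~\ref{prop:entire}. They tend to $1$ exponentially as $j+k\to\infty$, locally uniformly in $s$. Hence the identity holds on all of $\C$, and every zero of $Z(s+1;\theta,\beta,\phi)$ is a zero of $Z_X(s)$. By Theorem~\ref{thm:PP},
\[
 \cN_X(A+1,T)\ge\cN^{\rm tw}(A,T).
\]

Now apply Theorem~\ref{thm:twisted} with $\kappa'=\delta_0-\varepsilon/2$, which is at least $\delta(X)-\varepsilon$. Its first part gives (i), and it also gives (ii) when we let $A\to\infty$. Its second part gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main} and \eqref{eq:upper}, it is enough to find a Schottky group with $\delta_0=\delta_*$. In $\Hy^d$ take the $d$ translations of length $l$ along $d$ mutually orthogonal geodesics through a point. They generate a Schottky group for all $l\ge l_0$, where $l_0$ does not depend on $d$. Counting words shows that the dimension of its limit set is at least $\log(2d-1)/l$. This dimension depends continuously on $l$ \cite{Rue82} and tends to $0$ as $l\to\infty$. For large $d$ it therefore takes the value $\delta_*$.
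\end{proof}

\begin{rem}
The manifolds $X$ have dimension $(d+1)(4p+9)+3$. If $\Gamma_0$ is Fuchsian, the exponent $1+\delta_0p/(p+3)$ is thus approached in dimension $12p+30$. The extra dimensions are used in \eqref{eq:markov}, where they allow us to prescribe $q$ matrix coefficients of the powers of $g$ independently. An isometry of $\Hy^2$ has only three parameters, and this is why the argument does not extend to surfaces.
\end{rem}

\end{document}
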